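\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[numbers,sort&compress]{natbib}

\newcommand{\ind}{{\bf 1}}
\newcommand{\proba}{\mathbb P}
\newcommand{\esp}{\mathbb E}
\newcommand{\cov}{{\rm Cov}}
\newcommand{\var}{{\rm Var}}
\newcommand{\cum}{{\rm cum}}
\newcommand{\filF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calN}{\mathcal N}
\newcommand{\calT}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zd}{{\mathbb Z^d}}
\newcommand{\R}{\mathbb R}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Assumption}[Thm]{Assumption}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Example}[Thm]{Example}
\numberwithin{equation}{section}

\title[Gaussian--coboundary decompositions]{Gaussian--coboundary decompositions of stationary random fields}
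\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\sloppy
\begin{abstract}
We show that a weakly dependent stationary random field on $\Zd$ with more than two moments is, in a stationary coupling, exactly the sum of a Gaussian field and a coboundary in all $d$ directions. The result covers non-degenerate Bernoulli and strongly mixing fields with rapidly decaying coefficients, and needs no commuting filtration. It gives a single coupling under which the error in the Gaussian approximation of partial sums is tight over all rectangles, without any normalization. It also determines which pairs of such fields can be coupled in this way. In dimension one, under stronger moment assumptions, we prove that the third cumulant is the only obstruction to an error bounded in $L^r$, $r\ge1$, and we find the exact growth of the smallest mean-square error.
\end{abstract}
\maketitle

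\section{Introduction}

This paper compares a centered stationary random field $X=\{X_j\}_{j\in\Zd}$ with a Gaussian one, through weighted sums and partial sums
\[
S_b(X)=\sum_{j\in\Zd}b_jX_j,\qquad S_\Gamma(X)=\sum_{j\in\Gamma}X_j .
\]
Central limit theorems and invariance principles say that, under weak dependence, normalized sums are close in law to their Gaussian counterparts. We ask whether the field itself can be turned into a Gaussian field by a correction that cancels out in the sums.

For $d=1$, the model for such a statement is Gordin's decomposition \citep{gordin69}
\begin{equation}\label{eq:gordin}
X_j=D_j+g_j-g_{j-1},
\end{equation}
where $D$ is a sequence of martingale differences and $g$ is stationary. The coboundary $g_j-g_{j-1}$ telescopes, so the partial sums stay within a tight distance of a martingale. The conditions of Hannan \citep{hannan73} and Wu \citep{wu05} provide approximate versions of~\eqref{eq:gordin}. In each case the Gaussian law enters only afterwards, through a limit theorem for martingales.

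For $d\ge2$ there are analogues of~\eqref{eq:gordin} with orthomartingales \citep{gordin09,elmachkouri16}. They require a commuting filtration, which is available for Bernoulli random fields
\begin{equation}\label{eq:bernoulli}
X_j=F(\{\epsilon_{j+k}\}_{k\in\Zd}),\qquad \{\epsilon_k\}_{k\in\Zd}\ \text{i.i.d.}
\end{equation}
Limit theorems for these fields were proved under Wu's condition in \citep{elmachkouri13} and under Hannan's condition in \citep{volny14}. Klicnarov\'a, Voln\'y and Wang \citep{klicnarova16} treated general weights, and asked what approach should be taken when the independent structure~\eqref{eq:bernoulli} is absent. Much has since been learned about general commuting filtrations \citep{cuny25,giraudo24,volny26}. A mixing field, however, comes with no such filtration, and the classical central limit theorems for it \citep{bolthausen82,dedecker98} are not based on a decomposition.

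A second line of work constructs the sums and their Gaussian counterparts on one probability space. For i.i.d.~sequences with exponential moments, Koml\'os, Major and Tusn\'ady \citep{kmt} obtained a maximal error of order $\log n$ up to time $n$. For dependent sequences see \citep{berkes14,cuny20,merlevede12}. For Bernoulli fields with $p$ moments, Bonnerjee and Karmakar \citep{bonnerjee26} recently obtained an approximation by white noise with error $n^{\max\{d/p,(d-1)/2\}}$, up to logarithms, over the rectangles in a cube of side $n$. These results bound the maximum of the error, which in general must grow. On the other hand, for each \emph{fixed} $n$, a sum of $n$ terms can be coupled with a normal variable with bounded error \citep{dedecker08,rio09}. Neither type of result tells whether a single coupling of the whole processes can keep the error bounded at every scale.

We prove that it can. Let $\nabla_q$ be the difference operator in direction $q$. For non-degenerate fields with more than two moments and rapidly decaying dependence, Bernoulli or not, we construct jointly stationary fields $X,G,g$ such that
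\begin{equation}\label{eq:main}
X=G+\nabla_1\cdots\nabla_d\,g ,
\end{equation}
where $G$ is Gaussian with the covariance of $X$. For a rectangle $\Gamma$, the difference $S_\Gamma(X)-S_\Gamma(G)$ is then a signed sum of $2^d$ values of $g$, whatever the size of $\Gamma$. It follows that two such fields can be coupled with tight differences over rectangles if and only if their spectral densities agree on the coordinate hyperplanes. In particular, for $d=1$ the martingale differences in~\eqref{eq:gordin} can be replaced by i.i.d.~normal variables. To our knowledge, \eqref{eq:main} is new even for i.i.d.~sequences.

The integrability of $g$ has a threshold. With three moments, $\esp|g_0|^r<\infty$ for all $r<1$, and $r=1$ is in general impossible. For $d=1$ and sequences with all moments we describe what happens beyond the threshold. Let $\sigma^2$ and $\kappa$ be the asymptotic variance and third cumulant, and let $G$ be i.i.d.~$\calN(0,\sigma^2)$. If $\kappa=0$, then $g$ can be chosen in any given $L^r$. If $\kappa\ne0$, it cannot be integrable. In both cases
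\begin{equation}\label{eq:constant}
\min\ \limsup_{n\to\infty}\frac1{\log n}\,\esp\Big(\sum_{j=1}^n(X_j-G_j)\Big)^2=\frac{\kappa^2}{6\sqrt3\,\pi\sigma^4},
\end{equation}
where the minimum is over all stationary couplings.

Our dependence assumptions are stronger than Hannan's condition, and some strengthening is needed if $g$ is to have moments (Remark~\ref{rem:hannan}). For bounded sequences we show that one logarithm more than the classical mixing condition for the central limit theorem is enough for~\eqref{eq:main}. We do not improve the bounds on the maximal error quoted above, and we do not have an analogue of~\eqref{eq:constant} for $d\ge2$.

The proof of~\eqref{eq:main} rests on two ideas. The first is to run Lindeberg's replacement scheme on couplings of entire fields. We start from a Gaussian field and insert the variables $X_k$ one at a time, behind a front that crosses every coordinate line. The Gaussian variables ahead of the front absorb each change, so that the field is modified only by $\nabla_1\cdots\nabla_d$ of a finitely supported function. The second is to take this support to be a hyperbolic cross. With $p\in(2,3]$ moments, a cross of volume $v$ fails to absorb the change with probability about $v^{-p/2}$. Since $p>2$, a typical site is disturbed a bounded number of times on average, however long the sweep.

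Section~\ref{sec:2} contains the main result, Theorem~\ref{thm:1}. Its consequences for rectangular and weighted sums are drawn in Section~\ref{sec:3}. Section~\ref{sec:4} is devoted to sequences and to the proof of~\eqref{eq:constant}.

\section{A decomposition theorem}\label{sec:2}

For $j\in\Zd$ put $|j|=\max_q|j_q|$ and $s(j)=j_1+\cdots+j_d$, and let $\delta_j$ be the indicator of $\{j\}$. With $e_1,\dots,e_d$ the unit vectors, define operators on $\R^\Zd$ by
\[
(U_qx)_j=x_{j-e_q},\qquad \nabla_q=I-U_q,\qquad \square=\nabla_1\cdots\nabla_d .
\]
We shall also use $\Pi_t=I-\prod_q(I-U_q^t)$ for integers $t\ge0$. It is a signed sum of the translations by $t\sum_{q\in J}e_q$ over non-empty $J\subset\{1,\dots,d\}$, and
\begin{equation}\label{eq:push}
I-\Pi_t=\square\prod_{q=1}^d(I+U_q+\cdots+U_q^{t-1}).
\end{equation}

For stationary fields $X,Y$ and $r>0$, write $X\sim_rY$ if there is a jointly stationary triple $(X,Y,g)$, with the given laws for $X$ and $Y$, such that $X-Y=\square g$ and $\esp|g_0|^r<\infty$. Write $X\sim_0Y$ if no moment is required. These are equivalence relations. Indeed, two couplings that share a field can be \emph{glued} by making their other components conditionally independent given that field, and gluing preserves stationarity.

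A function of $m$ \emph{decays rapidly} if it is $O(m^{-a})$ for every $a$. Our dependence condition is projective. It uses a variant of the $\sigma$-algebras of Dedecker \citep{dedecker98}, namely
\[
\filF_m=\sigma(X_j: s(j)\le0,\ |j|>m),\qquad m\ge0 .
\]

\begin{Assumption}[$A_N$, for an integer $N\ge2$]
The field $X$ is stationary and centered, and $\esp|X_0|^p<\infty$ for some $p>N$. Moreover, for some $K\ge2$,
\[
\max_{a\le N}\ \max_{|i_1|,\dots,|i_a|\le m/K}\big\|\esp(X_{i_1}\cdots X_{i_a}\mid\filF_m)-\esp(X_{i_1}\cdots X_{i_a})\big\|_1
\]
decays rapidly.
\end{Assumption}

Let $\alpha_{N,\infty}(m)$ be the strong mixing coefficient between at most $N$ sites and an arbitrary set at distance at least $m$ from them. By the usual covariance inequality, the maximum above is at most $C\alpha_{N,\infty}(m/2)^{1-N/p}$. So $(A_N)$ holds for centered fields in $L^p$ whose coefficients $\alpha_{N,\infty}$ decay rapidly.

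We use the assumption in the following form. Let $P$ be a product of $a$ variables $X_i$ with $|i|\le m/K$. Let $P'$ be a product of $b$ variables $X_j$ with $s(j)\le0$, $|j|>m$, and of an $\filF_m$-measurable variable bounded by $1$. Then
\begin{equation}\label{eq:cov}
\cov(P,P')\ \text{decays rapidly, uniformly over such $P,P'$ with $a+b\le N$.}
\end{equation}
Indeed, $\esp(P\mid\filF_m)-\esp P$ is bounded in $L^{p/a}$. By interpolation it decays rapidly in $L^{p/(p-b)}$, and H\"older's inequality applies. In particular $\gamma(j)=\esp(X_0X_j)$ decays rapidly in $|j|$, so the spectral density $f(\theta)=\sum_j\gamma(j)e^{ij\cdot\theta}$ is smooth. We call $X$ \emph{non-degenerate} if $f>0$ on
\[
\calH=\{\theta\in[-\pi,\pi]^d:\theta_1\cdots\theta_d=0\}.
\]
For $d=1$ this says that $\sigma^2:=f(0)$ is positive.

We need three lemmas that do not involve the dependence of $X$. The first is a form of Goldstein's maximal coupling \citep{goldstein79}.

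\begin{Lem}\label{lem:max}
Let $E_1\subset E_2\subset\cdots$ be finite-dimensional subspaces of $\R^\Zd$, and let $\calT_n$ consist of the Borel sets invariant under translation by $E_n$. Let $H,H'$ be random fields such that
\[
t_n:=\sup_{A\in\calT_n}|\proba(H\in A)-\proba(H'\in A)|\to0 .
\]
Then they can be coupled so that $\proba(H'-H\notin E_n)\le t_n$ for all $n$.
\end{Lem}
\begin{proof}
Let $\mu_0,\mu_0'$ be the two laws. Given $\mu_{n-1},\mu'_{n-1}$, take the minimum of their images in the Polish space $\R^\Zd/E_n$. Lift it to a submeasure of each, and couple the two submeasures independently within each coset of $E_n$. Let $\mu_n,\mu_n'$ be the remainders. The parts removed up to step $n$ agree on $\calT_n$, so $\mu_n-\mu'_n=\mu_0-\mu'_0$ on $\calT_n$. Since $\mu_n$ and $\mu'_n$ are mutually singular on $\calT_n$, each has mass $t_n$. The sum of the partial couplings has the required property.
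\end{proof}

For this coupling we let $\nu$ be the first $n$ with $H'-H\in E_n$. Thus $\proba(\nu=n)\le t_{n-1}$, where $t_0=1$. The second lemma assembles couplings of this kind into a stationary one.

\begin{Lem}\label{lem:sweep}
Let $X,Y$ be stationary fields. Suppose that for each $M$ we have an enumeration $k_1,\dots,k_{M^d}$ of $\{1,\dots,M\}^d$ and fields $H^0,\dots,H^{M^d}$, of which the first agrees in law with $Y$ on this cube and the last with $X$. Suppose that each consecutive pair can be coupled so that $H^i-H^{i-1}=\square w^i$.
\begin{itemize}
\item[(i)] If $0<r\le1$ and $\sum_u\esp|w^i_u|^r$ is bounded in $i$ and $M$, then $X\sim_rY$. One triple serves for all such $r$.
\item[(ii)] Suppose that all the fields $\{w^i_{k_i+u}\}_u$ have the law of a fixed field $w$. If $\sum_u\proba(w_u\ne0)<\infty$, then $X\sim_0Y$. If $r\ge1$ and $\sum_u\|w_u\|_r<\infty$, then $X\sim_rY$.
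\end{itemize}
\end{Lem}
\begin{proof}
Glue the couplings, so that $H^{M^d}-H^0=\square g$ with $g=\sum_iw^i$. Move the origin to an independent uniform point of the cube. After this shift, $H^{M^d}$ and $H^0$ converge in law to $X$ and $Y$ in the product topology.

In case (i), every coordinate of the shifted $g$ has $r$-th moment at most $M^{-d}\sum_i\sum_u\esp|w^i_u|^r$, which is bounded. In case (ii) we have $\|g_v\|_r\le\sum_u\|w_u\|_r$ for $r\ge1$, and
\[
\proba(|g_v|>x)\le\sum_u\esp\min(1,|w_u|/x).
\]
The last sum tends to $0$ as $x\to\infty$ if $\sum_u\proba(w_u\neq0)<\infty$. So in all cases the shifted triples are tight. A subsequential limit is stationary, because the uniform law on the cube is asymptotically invariant in total variation. The identity passes to the limit, and so do the moment bounds, by Fatou's lemma.
\end{proof}

The third lemma spreads a point mass thinly over the half-space $\{s>0\}$, modulo the image of $\square$. It involves the hyperbolic crosses
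\[
R_n=\Big\{u\in\Zd:\prod_{q=1}^d(1+|u_q|)\le2^n\Big\},\qquad |R_n|\le Cn^{d-1}2^n .
\]

\begin{Lem}\label{lem:cross}
Let $m_n=2^{o(n)}$ be positive integers. For large $n$ and every $|j|\le2m_n$ there is $h_j$, finitely supported in $\{s>0\}$, such that $\delta_j-h_j=\square w$ with $w$ supported in $R_n$, and $\|h_j\|_{\ell^2}\le2^{-n/2+o(n)}$ uniformly in $j$.
\end{Lem}
\begin{proof}
Let $\pi_k$ be the uniform probability on $\{0,\dots,2^k-1\}$. For $a\in\{0,1,\dots\}^d$ consider the Haar function $\psi_a=\bigotimes_q(\pi_{a_q}-\pi_{a_q+1})$. Then $\delta_0=\sum_a\psi_a$ in $\ell^2$, and $\|\psi_a\|_{\ell^2}\le2^{-s(a)/2}$. Each factor has sum zero, so $\psi_a$ is $\square$ of a function supported in $\prod_q[0,2^{a_q+1})$. Hence $h=\delta_0-\sum_{s(a)<l}\psi_a$ is finitely supported in $[0,\infty)^d$ and has norm at most $Cl^{d-1}2^{-l/2}$, while $\delta_0-h$ is $\square$ of a function supported in $R_{l+d}$.

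Take $t=2dm_n+1$. By~\eqref{eq:push}, $\delta_j-\Pi_t\delta_j$ is $\square$ of the indicator of $j+[0,t)^d$, a subset of $R_n$ for large $n$. Moreover, $\Pi_t\delta_j$ is a signed sum of $2^d-1$ masses $\delta_i$ with $s(i)>0$ and $|i|\le Cm_n$. Define $h_j$ by replacing each $\delta_i$ with the translate of $h$ by $i$. Since $1+|i_q+u_q|\le(1+|i_q|)(1+|u_q|)$, we can choose $l=n-o(n)$ with $i+R_{l+d}\subset R_n$ for all these $i$.
\end{proof}

Here is the decomposition theorem. Until Section~\ref{sec:4}, $G$ denotes a centered Gaussian field with the covariance of $X$.

\begin{Thm}\label{thm:1}
Let $X$ be a non-degenerate stationary random field on $\Zd$, $d\ge1$.
\begin{itemize}
\item[(i)] If $(A_2)$ holds with $p\in(2,3]$, then there is a jointly stationary triple $(X,G,g)$ such that
\[
X=G+\square g\qquad\text{and}\qquad\esp|g_0|^r<\infty\ \text{ for all }0<r<p-2 .
\]
\item[(ii)] If $(A_3)$ holds and $\esp(X_iX_jX_k)=0$ for all $i,j,k$, then the triple can be chosen with $\esp|g_0|<\infty$.
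\end{itemize}
\end{Thm}

Example~\ref{ex:third} shows that the condition on third moments in (ii) cannot be dropped. A non-causal Bernoulli field need not satisfy $(A_2)$, since its distant values may determine all the $\epsilon_k$. This can be repaired with a coboundary. As in Wu's condition, let $X_j^*$ be obtained from~\eqref{eq:bernoulli} by resampling $\epsilon_0$.

\begin{Coro}\label{coro:bernoulli}
Let $X$ be a centered, non-degenerate Bernoulli random field in $L^p$, $p\in(2,3]$, such that $\|X_j-X_j^*\|_p$ decays rapidly in $|j|$. Then the conclusion of Theorem~\ref{thm:1}(i) holds.
\end{Coro}
\begin{proof}[Proof of Corollary~\ref{coro:bernoulli}]
Put $X_j^{[k]}=\esp(X_j\mid\epsilon_i:|i-j|\le k)$ and $Y^{(k)}=X^{[k]}-X^{[k-1]}$, with $X^{[-1]}=0$. Revealing the remaining $\epsilon_i$ one by one gives $\|X_0-X_0^{[k]}\|_p\le\sum_{|j|>k}\|X_j-X_j^*\|_p$. So $\|Y_0^{(k)}\|_p$ decays rapidly. Define
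\[
\widetilde X=\sum_{k\ge0}\Pi_{(2d+1)k}Y^{(k)}.
\]
By~\eqref{eq:push}, $X=\widetilde X+\square h$ for a Bernoulli field $h$ in $L^p$. Truncating the series approximates $\widetilde X_i$ and $h_i$ by functions of $\{\epsilon_u:|u-i|\le m\}$, with an $L^p$ error that decays rapidly. In particular the joint covariances of $(\widetilde X,h)$ are summable. The symbol of $\square$ vanishes on $\calH$, so $X$ and $\widetilde X$ have the same spectral density there.

The $k$-th term of $\widetilde X_j$ depends only on variables $\epsilon_{j-u}$ with $s(u)\ge(d+1)k\ge|u|/2$. If $s(j)\le0$ and $i=j-u$, this gives $|u|\le-2s(i)\le2d|i|$, and so $|j|\le(2d+1)|i|$. Hence the $\sigma$-algebra $\filF_m$ of $\widetilde X$ is independent of $\{\epsilon_i:|i|\le m/(2d+1)\}$. Together with the approximation above, this proves $(A_2)$ for $\widetilde X$ with $K=2(2d+1)$.

Let $(\widetilde G,h')$ be a stationary Gaussian pair with the covariances of $(\widetilde X,h)$. Then $\widetilde G+\square h'$ has the law of $G$. Apply Theorem~\ref{thm:1} to $\widetilde X$ and $\widetilde G$, and glue the three couplings.
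\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Set $N=2$ in case (i) and $N=3$ in case (ii). We may assume that $N<p\le N+1$. In both cases $X$ and $G$ have the same joint moments up to order $N$. Adding $\square Z$ to both fields, with $Z$ an independent Gaussian white noise, preserves the hypotheses and does not affect the conclusion. It makes $f$ positive off $\calH$. So we assume that $f\ge c_0>0$ everywhere.

Take $G$ independent of $X$. For a finite $\Lambda\subset\Zd$ let $\Sigma_\Lambda=(\gamma(i-j))_{i,j\in\Lambda}$, and define the linear predictor and the hybrid field
\[
(L_\Lambda x)_u=\sum_{i,j\in\Lambda}\gamma(u-i)(\Sigma_\Lambda^{-1})_{ij}\,x_j,
\qquad H^\Lambda=G-L_\Lambda G+L_\Lambda X .
\]
Then $H^\emptyset=G$, and $H^\Lambda=X$ on $\Lambda$. The operator $L_\Lambda$ is a projection onto the span of the functions $\gamma(\cdot-i)$, $i\in\Lambda$, and $G-L_\Lambda G$ is independent of $\{G_j\}_{j\in\Lambda}$.

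Fix a finite set $\Lambda\subset\{s\le0\}\setminus\{0\}$, and put $\Lambda'=\Lambda\cup\{0\}$, $H=H^\Lambda$, $H'=H^{\Lambda'}$. All estimates below are uniform in $\Lambda$. Write $\ell_j=L_{\Lambda'}\delta_j$, $G^\perp=G-L_{\Lambda'}G$ and $\eta(x)=x_0-(L_\Lambda x)_0$. Since $L_{\Lambda'}L_\Lambda=L_\Lambda$,
\begin{equation}\label{eq:hybrid}
H=G^\perp+\sum_{j\in\Lambda'}Y_j\ell_j,\qquad H'=G^\perp+\sum_{j\in\Lambda'}Y'_j\ell_j,
\end{equation}
where $Y,Y'$ are the restrictions of $H,H'$ to $\Lambda'$. Explicitly, $Y_j=Y_j'=X_j$ for $j\in\Lambda$, and
\[
Y_0=(L_\Lambda X)_0+\eta(G),\qquad Y_0'=(L_\Lambda X)_0+\eta(X).
\]
The field $G^\perp$ is independent of $(Y,Y')$. We shall use two estimates.

\begin{Lem}\label{lem:bounds}
\begin{itemize}
\item[(a)] $(L_\Gamma\delta_j)_u$ decays rapidly in $|u-j|$, uniformly over finite sets $\Gamma\ni j$.
\item[(b)] Let $P$ be a monomial of degree at most $N$ on $\R^{\Lambda'}$, and let $\chi$ be $\filF_m$-measurable with $|\chi|\le1$. Then $\esp[\chi(P(Y')-P(Y))]$ decays rapidly in $m$, uniformly in $P$, $\chi$ and $\Lambda$.
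\end{itemize}
\end{Lem}
\begin{proof}[Proof of Lemma~\ref{lem:bounds}]
(a) Let $\partial$ be the commutator with multiplication by the $q$-th coordinate. The matrix $\partial^a\Sigma_\Gamma$ has entries $(i_q-j_q)^a\gamma(i-j)$, so its operator norm is bounded uniformly in $\Gamma$. Also $\|\Sigma_\Gamma^{-1}\|\le1/c_0$. From $\partial(\Sigma_\Gamma^{-1})=-\Sigma_\Gamma^{-1}(\partial\Sigma_\Gamma)\Sigma_\Gamma^{-1}$ and Leibniz's rule, each $\partial^a(\Sigma_\Gamma^{-1})$ is uniformly bounded too. Thus $(\Sigma_\Gamma^{-1})_{ij}$ decays rapidly in $|i-j|$, and (a) follows.

(b) Expand the powers of $Y_0$ and $Y_0'$ by the binomial formula, expand $(L_\Lambda X)_0$, and integrate out $G$. By (a), we obtain a linear combination, with coefficients bounded in $\ell^1$, of terms
\[
\esp\big[\chi\,\big(\eta(X)^a-\esp\eta(G)^a\big)X_{j_1}\cdots X_{j_b}\big],\qquad a\ge1,\quad a+b\le N,\quad j_l\in\Lambda .
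\]
As $b\le2$, there is $\rho\in\{m,m/K,m/K^2\}$ such that no $|j_l|$ lies in $(\rho/K,\rho]$. The factor
\[
\big(\eta(X)^a-\esp\eta(G)^a\big)\prod_{|j_l|\le\rho/K}X_{j_l}
\]
has the same mean as the corresponding expression in $G$. That mean is zero, because $\eta(G)$ is independent of $\{G_j\}_{j\in\Lambda}$. So the term is the covariance of this factor with $\chi\prod_{|j_l|>\rho}X_{j_l}$. Now expand $\eta(X)^a$. By (a), the monomials containing some $X_i$ with $|i|>\rho/K$ have a rapidly decaying total coefficient. To the others we apply~\eqref{eq:cov} with $\rho$ in place of $m$.
\end{proof}

Choose a non-increasing, rapidly decaying $\varepsilon(m)$ that bounds $(2m+2)^{dN}$ times the absolute value of the quantity in (b), and also bounds $\|\ell_j\ind_{\{|u|>2m\}}\|_{\ell^2}$ for $j\in\Lambda'$, $|j|\le m$. Let $m_n$ be the least positive integer with $\varepsilon(m_n)\le4^{-n}$. Then $m_n$ is non-decreasing and $m_n=2^{o(n)}$. Put $\Lambda_n=\{j\in\Lambda':|j|\le m_n\}$ and
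\[
E_n=\{\square w:\ w\text{ is supported in }R_n,\ \ \square w=0\text{ on }\Lambda'\setminus\Lambda_n\}.
\]
These spaces increase with $n$. The rest of the proof has three parts.\medskip

\noindent 1) We claim that the numbers $t_n$ of Lemma~\ref{lem:max} satisfy
\begin{equation}\label{eq:tv}
t_n\le2^{-np/2+o(n)}.
\end{equation}
For finitely supported $b$, the variance of $S_b(G^\perp)$ is the minimum of $\var\, S_{b-b'}(G)$ over $b'$ supported in $\Lambda'$. It is therefore at least $c_0\sum_{u\notin\Lambda'}b_u^2$. So $G^\perp$ is, in law, the sum of a white noise of variance $c_0$ on $\Zd\setminus\Lambda'$ and an independent Gaussian field.

For large $n$ and $j\in\Lambda_n$, define, with $h_u$ from Lemma~\ref{lem:cross},
\[
\ell_j'=\sum_{|u|\le2m_n}\ell_j(u)\,h_u+\ell_j\ind_{\{|u|>2m_n\}} .
\]
Since $\ell_j=\delta_j$ on $\Lambda'$ and $\Lambda'\subset\{s\le0\}$, the function $\ell'_j$ vanishes on $\Lambda'$. Hence $\ell_j-\ell_j'\in E_n$. By Lemma~\ref{lem:bounds}(a), $\|\ell_j'\|_{\ell^2}\le\beta_n$ for some $\beta_n=2^{-n/2+o(n)}$.

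Let $A\in\calT_n$ and $\Phi(y)=\proba(G^\perp+\sum_jy_j\ell_j\in A)$ for $y\in\R^{\Lambda'}$. By the invariance of $A$, we may replace $\ell_j$ with $\ell_j'$ for every $j\in\Lambda_n$. The Cameron--Martin formula for the white noise then shows that $\Phi$ is smooth in the variables $\{y_j\}_{j\in\Lambda_n}$, with partial derivatives of order $a\le4$ bounded by $C\beta_n^a$. Expand $\Phi$ in these variables at $0$ up to order $N$. With $z=\beta_n\sum_{j\in\Lambda_n}|y_j|$, the remainder is at most $C\min(z^N,z^{N+1})\le Cz^p$.

The other coordinates of $Y$ and $Y'$ coincide and are $\filF_{m_n}$-measurable. So the Taylor coefficients of $\Phi(Y)$ and $\Phi(Y')$ are the same bounded, $\filF_{m_n}$-measurable variables. By~\eqref{eq:hybrid} and Lemma~\ref{lem:bounds}(b),
\[
|\proba(H'\in A)-\proba(H\in A)|=|\esp\Phi(Y')-\esp\Phi(Y)|\le C4^{-n}+C(\beta_nm_n^d)^p .
\]
As $p\le4$, this is~\eqref{eq:tv}.\medskip

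\noindent 2) Couple $H$ and $H'$ by Lemma~\ref{lem:max}. Then $H'-H=\square w$ with $w$ supported in $R_\nu$. We show that
\begin{equation}\label{eq:onesite}
\sum_{u\in\Zd}\esp|w_u|^r\le C_r,\qquad 0<r<p-2 .
\end{equation}
On $\{\nu=n\}$ we have $w_u=S_\Gamma(H'-H)$, where $\Gamma$ is the set of $j\in R_n+\{0,1\}^d$ with $j\le u$ coordinatewise. On this event $H$ and $H'$ agree on $\Lambda'\setminus\Lambda_n$. Therefore
\[
|w_u|\le|S_\Gamma(H-L_{\Lambda'}H)|+|S_\Gamma(H'-L_{\Lambda'}H')|+C\sum_{j\in\Lambda_n}(|H_j|+|H'_j|).
\]
Both $H-L_{\Lambda'}H$ and $H'-L_{\Lambda'}H'$ have the law of $G^\perp$, so the first two sums are Gaussian with variance at most $C|R_n|$. The last term has $L^p$ norm at most $Cm_n^d$. By H\"older's inequality, for every $a>r$,
\[
\esp\big(|w_u|^r\ind_{\{\nu=n\}}\big)\le C_a|R_n|^{r/2}\,t_{n-1}^{1-r/a}+Cm_n^{dr}\,t_{n-1}^{1-r/p}.
\]
Since $a$ is arbitrary, \eqref{eq:tv} bounds the left side by $2^{n(r-p)/2+o(n)}$. Summing over $u\in R_n$ gives $2^{n(2+r-p)/2+o(n)}$, which is summable in $n$. This proves~\eqref{eq:onesite}.\medskip

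\noindent 3) Enumerate $\{1,\dots,M\}^d$ so that $s(k_i)$ is non-decreasing, and let $H^i=H^{\{k_1,\dots,k_i\}}$. After translation by $-k_i$, the pair $(H^{i-1},H^i)$ is of the form just treated. Apply Lemma~\ref{lem:sweep}(i) and~\eqref{eq:onesite}, with all $r\in(0,p-2)$ in case (i), and with $r=1<p-2$ in case (ii).
\end{proof}

\begin{Rem}
Lindeberg's method for mixing sequences and fields is developed in \citep{rio95,dedecker98}. The use of Gaussian summands as a smoothing device in strong approximation goes back to Sakhanenko \citep{sakhanenko84}. Zhai \citep{zhai18} telescopes transport distances between hybrid sums of independent vectors. Lemma~\ref{lem:bounds}(a) is a simple case of the theory of matrices with off-diagonal decay \citep{jaffard90}, and hyperbolic truncation of Haar series is classical in approximation theory. What is specific here is that each replacement preserves the sum along every coordinate line exactly.
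\end{Rem}

\section{Couplings of rectangular and weighted partial sums}\label{sec:3}

Call a field \emph{admissible} if it satisfies the hypotheses of Theorem~\ref{thm:1}(i) or of Corollary~\ref{coro:bernoulli}. Summation by parts in~\eqref{eq:main} and the subadditivity of $|x|^r$ for $r\le1$ give an estimate for all weights under one coupling.

\begin{Coro}\label{coro:weights}
An admissible field $X$ has a stationary coupling with $G$ such that, for all $0<r<p-2$ and all finitely supported $b$,
\[
\esp|S_b(X)-S_b(G)|^r\le C_r\sum_{j\in\Zd}|(\square b)_j|^r .
\]
In particular $\esp|S_\Gamma(X)-S_\Gamma(G)|^r\le2^dC_r$ for every rectangle $\Gamma$. Under the hypotheses of Theorem~\ref{thm:1}(ii), the same holds with $r=1$.
\end{Coro}

For $r=1$ the right side is a multiple of the Vitali variation of $b$. It stays bounded for $b_j=\varphi(j/n)$ with $\varphi$ smooth and compactly supported, whereas $S_b(X)$ is of order $n^{d/2}$. We can also decide when two fields can be coupled at a tight distance.

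\begin{Coro}\label{coro:class}
For admissible fields $X,X'$ with spectral densities $f,f'$, the following are equivalent.
\begin{itemize}
\item[(a)] Under some coupling, the variables $S_\Gamma(X)-S_\Gamma(X')$, indexed by all rectangles $\Gamma$, form a tight family.
\item[(b)] $f=f'$ on $\calH$.
\item[(c)] $X\sim_rX'$ for some $r>0$.
\end{itemize}
\end{Coro}
\begin{proof}
Clearly (c) implies (a). Assume (a), and let $b$ be finitely supported in $\{j_q=0\}$. By Corollary~\ref{coro:weights}, $n^{-1/2}\sum_{t=1}^n\sum_jb_jX_{j+te_q}$ is asymptotically normal, and the limiting variance is the mean of $|\widehat b|^2f$ over $\{\theta_q=0\}$. By (a) the limit is the same for $X'$. Since $b$ and $q$ are arbitrary and $f,f'$ are even and continuous, (b) follows.

Assume (b), and put $\omega(\theta)=\prod_q(1-e^{i\theta_q})$. The functions $(f+|\omega|^2)^{1/2}$ and $(f'+|\omega|^2)^{1/2}$ are smooth. So they are the Fourier transforms of rapidly decaying kernels $a$ and $a'$. Their difference vanishes on $\calH$ and is therefore a smooth multiple of $\omega$. For a standard white noise $Z$, this gives $a*Z\sim_2a'*Z$. Finally, $a*Z$ has the law of $G+\square Z$ with $G$ independent of $Z$, and likewise for $a'$. Now (c) follows from~\eqref{eq:main} and transitivity.
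\end{proof}

\begin{Rem}
A rapidly decaying kernel on $\Z$ is a multiple of $\delta_0$ plus the difference of another such kernel. Apply this in each variable to the kernel $a$ above. We find that every admissible field has a stationary representation
\[
X=\sigma Z+\sum_{\emptyset\ne J\subsetneq\{1,\dots,d\}}\Big(\prod_{q\in J}\nabla_q\Big)(a_J*Z)+\square g,
\]
where $a_J$ is supported in $\{j:j_q=0\text{ for }q\notin J\}$. This has the shape of the orthomartingale--coboundary decompositions of \citep{gordin09,elmachkouri16}, with the commuting filtration generated by $Z$, although $g$ need not be adapted or integrable. For rapidly mixing fields it answers the question of \citep{klicnarova16} as follows: up to the term $\square g$, such a field is a linear Gaussian Bernoulli field.
\end{Rem}

The next example shows that for $p=3$ the range $r<1$ in Theorem~\ref{thm:1}(i) is optimal in every dimension, even for bounded fields.

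\begin{Example}\label{ex:third}
Let $X$ be i.i.d.~and centered, with variance $1$, $\esp|X_0|^3<\infty$ and $\kappa=\esp X_0^3\neq0$. We show that $X\sim_1G$ fails. By restricting to a coordinate line we may take $d=1$. Suppose that $S_n=W_n+g_n-g_0$, where $S_n,W_n$ are the partial sums of $X,G$ and $g_0$ is integrable. By uniform integrability of $g_n-g_0$,
\[
\esp e^{iS_n/\sqrt n}=e^{-1/2}+\frac i{\sqrt n}\,\esp\big[(g_n-g_0)e^{iW_n/\sqrt n}\big]+o(n^{-1/2}).
\]
Approximate $\esp(g_0\mid G)$ in $L^1$ by a function of finitely many coordinates. This shows that $\esp(g_0e^{iW_n/\sqrt n})\to e^{-1/2}\esp g_0$. By stationarity the same holds with $g_n$ in place of $g_0$. So the right side is $e^{-1/2}+o(n^{-1/2})$. But the left side equals $e^{-1/2}(1-i\kappa/(6\sqrt n))+o(n^{-1/2})$, a contradiction.
\end{Example}

\begin{Rem}\label{rem:hannan}
If a sequence satisfies $X\sim_rG$ for some $r>0$, with $G$ i.i.d.~normal, then Markov's inequality gives a polynomial rate in its central limit theorem. There are bounded stationary ergodic martingale differences for which that rate is arbitrarily slow \citep{elmachkouri04}. So Hannan's condition alone does not imply the conclusion of Theorem~\ref{thm:1}, however fast its coefficients decay.
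\end{Rem}

\section{Refinements for stationary sequences}\label{sec:4}

From now on $d=1$, $\nabla=\square$, and $G$ is i.i.d.~$\calN(0,\sigma^2)$. Simpler hybrids are available here. Let $Y$ be an i.i.d.~sequence independent of $X$, such that $Y_0$ is the sum of a non-degenerate normal variable and an independent one. Let $H^k_j=X_j$ for $j\le k$ and $H^k_j=Y_j$ for $j>k$. The laws of these hybrids are translates of one another. So, to apply Lemma~\ref{lem:sweep}(ii), it suffices to couple $H^0$ with $H^{-1}$.

Let $E(m,v)$ be the space of sequences supported in $[-m,v]$ with sum zero. Its elements have the form $\nabla w$ with $w$ supported in $[-m,v]$. A Borel set $A$ invariant under $E(m,v)$ depends only on the coordinates outside this interval and on the sum of those inside. Integrating out $Y_1,Y_2,\dots$ gives
\begin{equation}\label{eq:lindeberg}
\proba(H^0\in A)-\proba(H^{-1}\in A)=\esp\phi(T+X_0)-\esp\phi(T+Y_0),
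\end{equation}
where $T=X_{-m}+\cdots+X_{-1}$ and $\phi$ is an $\filF_m$-measurable random function. The Gaussian part of $Y_1+\cdots+Y_v$ ensures that $|\phi^{(a)}|\le C_av^{-a/2}$ for all $a\ge0$.

\subsection{The optimal mean-square error}
Put $\kappa=\sum_{i,j\in\Z}\esp(X_0X_iX_j)$. The convergence of this series is part of Lemma~\ref{lem:cumulants}.

\begin{Thm}\label{thm:2}
Let $X$ be a sequence that satisfies $(A_N)$ for every $N$, with $\sigma^2>0$.
\begin{itemize}
\item[(i)] If $\kappa=0$, then $X\sim_rG$ for every $r<\infty$. If $\kappa\ne0$, then $X\sim_1G$ fails.
\item[(ii)] Formula~\eqref{eq:constant} holds. The minimum is attained by a coupling for which the upper limit is a limit.
\end{itemize}
\end{Thm}

For example, the simple random walk can be coupled with a Gaussian walk so that the mean-square distance is bounded for all time. We reduce the theorem to a convenient i.i.d.~model, and then prove matching upper and lower bounds for that model.

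\begin{Lem}\label{lem:cumulants}
For $X$ as in Theorem~\ref{thm:2}, the series
\[
\kappa_a=\sum_{\max(i_1,\dots,i_a)=0}\cum(X_{i_1},\dots,X_{i_a})
\]
converge absolutely, and $\kappa_2=\sigma^2$, $\kappa_3=\kappa$. Let $r\ge2$ be an integer. If $Y$ is as above, has all moments, and has cumulants $\kappa_a$ for $a\le8r$, then $X\sim_rY$.
\end{Lem}
\begin{proof}
Consider variables at sites $i_1\le\cdots\le i_a$. We allow the first to be any function of $\{X_j\}_{j\le i_1}$ bounded by $1$. Choose $l$ to maximize $(2K+1)^l(i_{l+1}-i_l)$. Then the gap $i_{l+1}-i_l$ is at least $2K(i_a-i_{l+1})$, and at least a fixed fraction of $i_a-i_1$. Translate $i_{l+1}$ to $0$ and apply~\eqref{eq:cov} with $m$ equal to half the gap. All mixed moments factorize across the gap up to a rapidly decaying error. A joint cumulant vanishes under exact factorization, so ours decays rapidly in $i_a-i_1$. This proves the convergence. The formulas for $\kappa_2$ and $\kappa_3$ follow from stationarity.

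Let $N=8r$, and let $\chi$ be $\filF_m$-measurable with $|\chi|\le1$. For $a\le N$, the $a$-th cumulants of $T+X_0$ and $T+Y_0$ differ by the terms of $\kappa_a$ that have an index less than $-m$. Their joint cumulants with one copy of $\chi$ differ by the sum of $\cum(\chi,X_{i_1},\dots,X_{i_a})$ over indices in $[-m,0]$ with maximum $0$. Both differences decay rapidly. Moments are polynomials in cumulants, and all these cumulants grow at most polynomially in $m$. So $\esp[\chi((T+X_0)^a-(T+Y_0)^a)]$ decays rapidly, uniformly in $\chi$.

Choose non-decreasing integers $m_n=2^{o(n)}$ that make these quantities at most $2^{-nN}$, and put $E_n=E(m_n,2^n)$. Expanding $\phi$ in~\eqref{eq:lindeberg} at $0$ to order $N$ gives $t_n\le2^{-n(N+1)/2+o(n)}$. Under the coupling of Lemma~\ref{lem:max}, $H^0-H^{-1}=\nabla w$. On $\{\nu=n\}$, $w$ is supported in $[-m_n,2^n]$ and is bounded by the sum of $|H^0_j|+|H^{-1}_j|$ over that interval. By H\"older's inequality,
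\[
\sum_u\|w_u\|_r\le C\sum_n4^n\,t_{n-1}^{1/(2r)},
\]
which is finite because $N+1>8r$. Lemma~\ref{lem:sweep}(ii) concludes the proof.
\end{proof}

The model is
\begin{equation}\label{eq:model}
Y=\xi+Z/\sqrt2,
\end{equation}
where $Z$ is a standard Gaussian white noise, and $\xi$ is an independent, bounded, centered i.i.d.~sequence with $\esp\xi_0^2=1/2$ and $\esp\xi_0^3=\kappa$. Thus $\sigma=1$ in the next two propositions. Let $(\Delta x)_j=x_{j+1}-2x_j+x_{j-1}$, let $P_t=e^{t\Delta}$ have kernel $p_t$, and put $\lambda(\theta)=2-2\cos\theta$. Powers of sequences are taken coordinatewise.

\begin{Prop}\label{prop:upper}
For the model~\eqref{eq:model} there is a stationary triple $(Y,G,g)$, with $g_0$ in every $L^r$, such that
\begin{equation}\label{eq:expansion}
Y=G+\kappa V+\nabla g,\qquad V=-\frac12\int_0^\infty\Delta P_t\big[(P_tG)^2\big]\,dt .
\end{equation}
Moreover, $\esp(V_1+\cdots+V_n)^2\sim(\log n)/(6\sqrt3\,\pi)$.
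\end{Prop}
\begin{proof}
We first work on the cycle $\Z/M\Z$, for $0\le t\le M$. Put $\delta=(1+t)^{-1/4}$. Write $O(\delta^a)$ for a random variable, or for the coordinates of a random vector, whose $L^r$ norm is at most $C_r\delta^a$ for every $r$, uniformly in $M$ and $t$. We use the standard heat kernel bounds: the entries of $P_t$ are at most $C\delta^2$, and the rows of $\nabla P_t$ and $\Delta P_t$ have $\ell^1$ norms at most $C\delta^2$ and $C\delta^4$.

Start the diffusion $dy=\Delta y\,dt+(-2\Delta)^{1/2}dB$ from $Y$. At time $t$ it has the law of
\[
y=P_t\xi+\Sigma_t^{1/2}Z,\qquad \Sigma_t=I-\tfrac12P_{2t}.
\]
Let $\mu_t$ be the density of $y$, and put $\rho_t(x)=x+\operatorname{grad}\log\mu_t(x)$. The Fokker--Planck equation reads $\partial_t\mu_t+\operatorname{div}(\mu_t\,\Delta\rho_t)=0$. As $\xi$ is bounded, $\rho_t$ is smooth and Lipschitz, uniformly in $t\le M$. Hence the solution of
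\[
\dot x_t=\Delta\rho_t(x_t),\qquad x_0=Y,
\]
has density $\mu_t$ at time $t$.

To compute $\rho_t$, put $z=\Sigma_t^{-1}(y-P_t\xi)$, $\zeta=P_tz$ and $\eta=\xi-\zeta/2$. Then $y-z=P_t\eta$ and $\operatorname{grad}\log\mu_t(y)=-\esp(z\mid y)$, so
\begin{equation}\label{eq:score}
\rho_t(y)=P_t\,\esp(\eta\mid y).
\end{equation}
The vector $\zeta$ is centered Gaussian with covariance $Q=P_{2t}\Sigma_t^{-1}=\sum_{i\ge1}2^{1-i}P_{2it}$, whose entries are at most $C\delta^2$. Thus $\zeta=O(\delta)$, and likewise $P_ty=O(\delta)$. Note also that $\zeta=P_t\Sigma_t^{-1}y-Q\xi$.

Let $\esp^j$ denote conditional expectation given $y$ and $\{\xi_i\}_{i\ne j}$. Put $q=Q_{jj}$ and $c_j=\zeta_j+q\xi_j$, which is a function of these conditioning variables. By Bayes' formula, the conditional law of $\xi_j$ is its original law tilted by $\exp(c_jx-qx^2/2)$. The moments of the tilted law have bounded derivatives in $(c_j,q)$, so Taylor's formula gives
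\[
\esp^j\xi_j=\frac{c_j}2+\frac\kappa2(c_j^2-q)+O(\delta^3),\qquad \esp^j\xi_j^2=\frac12+O(\delta).
\]
Since $\eta_j=(1+q/2)\xi_j-c_j/2$ and $c_j^2=\zeta_j^2+O(\delta^3)$, it follows that
\begin{equation}\label{eq:cavity}
\esp^j\eta_j=\frac\kappa2(\zeta_j^2-q)+O(\delta^3)=O(\delta^2),\qquad\esp^j(\eta_j\xi_j)=\frac12+O(\delta).
\end{equation}

Next let $R=P_{2t}\eta=P_ty-\zeta$. Then $R=O(\delta)$, and $\esp(R\mid y)=O(\delta^2)$ by~\eqref{eq:cavity}. The variable $R_k-Q_{kj}\xi_j$ is a function of $y$ and $\{\xi_i\}_{i\neq j}$. So~\eqref{eq:cavity} gives $\esp^j(\eta_jR_k)=Q_{kj}/2+O(\delta^3)$. Averaging over $j$ with the weights $(P_{2t})_{kj}$ shows that $\esp(R_k^2\mid y)$ is a constant plus $O(\delta^3)$. Substituting $\zeta=P_ty-R$ in~\eqref{eq:cavity}, we obtain
\begin{equation}\label{eq:second}
\esp(\eta\mid y)=\frac\kappa2(P_ty)^2+a_t+O(\delta^3),
\end{equation}
where $a_t$ is deterministic and does not depend on the coordinate.

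These are statements about functions of $y$, so they hold with $x_t$ in place of $y$. By~\eqref{eq:score} and~\eqref{eq:cavity}, $\dot x_t=O(\delta^6)$. Hence $x_M-x_t=O(\delta^2)$ and $(P_tx_t)^2=(P_tx_M)^2+O(\delta^3)$. Integrating the differential equation and using~\eqref{eq:second}, we get
\[
Y=x_M-\frac\kappa2\int_0^M\Delta P_t\big[(P_tx_M)^2\big]dt+\nabla g,\qquad g=\int_0^MO(\delta^5)\,dt=O(1).
\]
The construction commutes with rotations of the cycle. Extend all vectors periodically and let $M\to\infty$ along a subsequence. The coordinates of $P_M\xi$ tend to $0$ in probability and $\Sigma_M\to I$ entrywise, so $x_M$ converges in law to $G$. The integrand is $O(\delta^6)$ uniformly in $M$, and for bounded $t$ the kernels have uniformly small tails. So the identity passes to the limit, which gives~\eqref{eq:expansion}.

The sequence $V$ lies in the second Gaussian chaos. Integrating in $t$ and using Wick's formula, we find its spectral density
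\[
f_V(\theta)=\frac1{4\pi}\int_{-\pi}^\pi\frac{\lambda(\theta)^2\,d\varphi}{(\lambda(\theta)+\lambda(\varphi)+\lambda(\theta-\varphi))^2}.
\]
Substitute $\varphi=\theta/2+|\theta|u$. By dominated convergence, as $\theta\to0$,
\[
f_V(\theta)\sim\frac{|\theta|}{4\pi}\int_\R\frac{du}{(3/2+2u^2)^2}=\frac{|\theta|}{12\sqrt3}.
\]
The variance of $V_1+\cdots+V_n$ equals $\pi^{-1}\int_{-\pi}^\pi(1-\cos n\theta)f_V(\theta)\lambda(\theta)^{-1}d\theta$, and is therefore equivalent to $(\log n)/(6\sqrt3\,\pi)$.
\end{proof}

\begin{Prop}\label{prop:lower}
Consider any stationary coupling of the model~\eqref{eq:model} with $G$, and put $D=Y-G$ and $v_n=\esp(D_1+\cdots+D_n)^2$. If $a\ge0$ and $v_n\le a\log n+C$ for all $n\ge1$, then $a\ge\kappa^2/(6\sqrt3\,\pi)$.
\end{Prop}
\begin{proof}
Let $\mu_D$ be the spectral measure of $D$, and put $\omega_L(x)=\int_0^Le^{-tx}dt$ for $L\ge1$. We have $v_n=2\int(1-\cos n\theta)\lambda^{-1}d\mu_D$, and $p_L$ has Fourier transform $e^{-L\lambda}$ and variance $2L$. So, by Jensen's inequality,
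\begin{equation}\label{eq:energy}
\int\omega_L(\lambda)\,d\mu_D=\frac12\sum_{n\in\Z}p_L(n)v_{|n|}\le\frac a4\log L+C.
\end{equation}
In particular $\esp(P_tD)_0^2\le C\log(2+t)/(1+t)$.

Apply the identity $x^3-y^3=3y^2(x-y)+(x-y)^2(x+2y)$ to $x=(P_tY)_0$ and $y=(P_tG)_0$. Both have $L^6$ norm at most $C(1+t)^{-1/4}$. By H\"older's inequality, the last term has $L^1$ norm at most
\[
C\|x-y\|_2^{3/2}(\|x\|_6+\|y\|_6)^{3/2}\le C(1+t)^{-9/8}\log(2+t),
\]
which is integrable in $t$. Take expectations, integrate over $[0,L]$, and use stationarity and the symmetry of $p_t$. We get
\begin{equation}\label{eq:test}
\kappa I_L=3\,\esp(D_0F_0)+O(1),\qquad I_L=\int_0^L\sum_jp_t(j)^3\,dt,
\end{equation}
where $F$ is the centered version of $\int_0^LP_t[(P_tG)^2]\,dt$.

Put $\Theta=\lambda(\theta_1)+\lambda(\theta_2)+\lambda(\theta_1+\theta_2)$, and let $\iint$ denote the mean over $[-\pi,\pi]^2$. Then $\sum_jp_t(j)^3=\iint e^{-t\Theta}\sim1/(4\sqrt3\,\pi t)$. Hence
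\[
I_L=\iint\omega_L(\Theta)\sim\frac{\log L}{4\sqrt3\,\pi}.
\]
Let $\mu_F$ be the spectral measure of $F$. Use Wick's formula, the inequality $1/\omega_L(x)\le x+1/L$, and the symmetry between the three terms of $\Theta$:
\[
\int\frac{d\mu_F}{\omega_L(\lambda)}\le2\iint\omega_L(\Theta)^2\Big(\frac\Theta3+\frac1L\Big)\le\frac23I_L+C .
\]
The last step uses $\omega_L(\Theta)\le\min(L,1/\Theta)$. By~\eqref{eq:energy}, \eqref{eq:test} and the Cauchy--Schwarz inequality for spectral measures,
\[
|\kappa|I_L\le3\Big(\frac a4\log L+C\Big)^{1/2}\Big(\frac23I_L+C\Big)^{1/2}+C.
\]
Letting $L\to\infty$ gives $\kappa^2/(4\sqrt3\,\pi)\le3a/2$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Fix an integer $r\ge2$ and put $N=8r$. For a block length $B$, let
\[
\bar X_i=(\sigma^2B)^{-1/2}\sum_{(i-1)B<j\le iB}X_j,
\]
and define $\bar G$ in the same way. The sequence $\bar X$ satisfies the hypotheses of the theorem, with $\bar\kappa_a=\kappa_a\sigma^{-a}B^{1-a/2}$. For $a\geq3$ these numbers tend to $0$ as $B\to\infty$.

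Gaussian quadrature gives a law with $N+1$ atoms, all of positive mass, that has the first $N$ moments of $\calN(0,1/2)$. The Vandermonde matrix is invertible, so all nearby moment vectors are realized on the same atoms. Thus for large $B$ there is a model $Y$ as in~\eqref{eq:model} with cumulants $\bar\kappa_a$, $a\le N$. By Lemma~\ref{lem:cumulants}, $\bar X\sim_rY$.

Every stationary coupling of $X$ and $G$ induces one of $\bar X$ and $\bar G$. Conversely, given the latter, sample $X$ and $G$ conditionally on their block sums, independently of each other. The result is invariant under the shift by $B$, and a uniform random shift in $\{1,\dots,B\}$ makes it stationary. In both directions the relations $\sim_1$ and $\sim_r$ are preserved, by setting $g_{iB}=\sigma\sqrt B\,\bar g_i$ and $\nabla g=X-G$. Also
\[
\Big\|\sum_{j=1}^n(X_j-G_j)\Big\|_2=\sigma\sqrt B\,\Big\|\sum_{1\le i\le n/B}(\bar X_i-\bar G_i)\Big\|_2+O(1).
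\]
Gluing with $\bar X\sim_rY$ changes these norms by $O(1)$. Part (i) now follows from~\eqref{eq:expansion} and Example~\ref{ex:third}. Part (ii) follows from Propositions~\ref{prop:upper} and~\ref{prop:lower}, since $\sigma^2B\bar\kappa_3^2=\kappa^2/\sigma^4$.
\end{proof}

\begin{Rem}
Transport along a heat flow, as in Proposition~\ref{prop:upper}, is the construction studied by Kim and Milman \citep{kim12}. Expansions of the score along such a flow are used by Bonis \citep{bonis20} for sums of independent vectors. The way a sharp logarithmic constant arises from a linearized transport problem parallels the work of Ambrosio, Stra and Trevisan \citep{ambrosio19} on random matching.
\end{Rem}

\subsection{A decomposition under slow mixing}
Rapid decay is not needed if we ask only for a measurable $g$. With $\mathcal M=\sigma(X_j:j\le0)$, put
\[
\tau(k)=\sup_{j\ge i\ge k}\big(\|\esp(X_i\mid\mathcal M)\|_1+\|\esp(X_iX_j\mid\mathcal M)-\esp(X_iX_j)\|_1\big).
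\]
For a bounded centered sequence, $\tau(k)$ is at most a constant times the strong mixing coefficient $\alpha(k)$. The classical condition for the central limit theorem in this case is $\sum_k\alpha(k)<\infty$ \citep[Chapter 18]{ibragimov71}.

\begin{Thm}\label{thm:3}
Let $X$ be a bounded, centered stationary sequence with $\sum_k\tau(k)\log k<\infty$ and $\sigma^2>0$. Then $X\sim_0G$.
\end{Thm}
\begin{proof}
Take $Y=G$ and $E_n=E(n,n)$. Let $n\ge4$, $l=\lfloor\sqrt n\rfloor$ and $T_i=\sum_{-n\le j\le-i}X_j$. The right side of~\eqref{eq:lindeberg} equals
\begin{equation}\label{eq:taylor}
\esp[\phi'(T_1)X_0]+\tfrac12\esp[\phi''(T_1)(X_0^2-\sigma^2)]+O(n^{-3/2}).
\end{equation}
We estimate it as in \citep{rio95}. Write $\phi'(T_1)=\phi'(0)+\sum_{i=1}^n(\phi'(T_i)-\phi'(T_{i+1}))$. The term $\phi'(0)$ contributes $O(n^{-1/2}\tau(n))$, and a term with $i>l$ contributes $O(\tau(i)/n)$. For $i\le l$, the variable
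\[
\phi'(T_i)-\phi'(T_{i+1})-\phi''(T_{2i+1})X_{-i}
\]
is a function of $\{X_j\}_{j\le-i}$ bounded by $Cin^{-3/2}$. So the $i$-th term contributes $\esp[\phi''(T_{2i+1})X_{-i}X_0]+O(i\tau(i)n^{-3/2})$.

For $0\le i\le l$, telescoping from $\phi''(T_{2i+1})$ to $\phi''(T_{i+l+1})$ gives
\[
|\cov(\phi''(T_{2i+1}),X_{-i}X_0)|\le Cn^{-3/2}\sum_{i<j\le l}\tau(j)+Cn^{-1}\tau(l).
\]
Moreover, $|\gamma(i)|\,|\esp\phi''(T_{2i+1})-\esp\phi''(T_1)|\le Ci\tau(i)n^{-3/2}$. What remains of~\eqref{eq:taylor} is
\[
\esp\phi''(T_1)\Big(\sum_{i=1}^l\gamma(i)+\frac{\gamma(0)-\sigma^2}2\Big)=O\Big(\frac1n\sum_{i>l}\tau(i)\Big).
\]
Collecting terms, and using that $\tau$ is non-increasing, we get
\[
t_n\le C\Big(n^{-3/2}+n^{-1/2}\tau(n)+\frac1n\sum_{i\ge1}\min\Big(1,\frac i{\sqrt n}\Big)\tau(i)\Big).
\]
Hence $\sum_nt_n\le C+C\sum_i\tau(i)\log(1+i)<\infty$. Under the coupling of Lemma~\ref{lem:max}, $H^0-H^{-1}=\nabla w$ with $\sum_u\proba(w_u\ne0)\le\esp(2\nu+1)<\infty$. The theorem follows from Lemma~\ref{lem:sweep}(ii).
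\end{proof}

\end{document}
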